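\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CC}{\mathcal C}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Blow-up for incompressible Hookean elastodynamics]{Finite Time Blow-up for Incompressible Hookean Elastodynamics in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of unforced incompressible Hookean elastodynamics in $\R^4$, with smooth compactly supported data, whose velocity and deformation gradient become unbounded in finite time. The result also holds in $\R^{4m}$, and on $\mathbb T^n$ for every $n\ge4$. Quaternionic twists reduce the system to spherically symmetric wave maps into $\Sp^2$, and we prove that these can blow up in every dimension $d\ge6$.
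\end{abstract}
\maketitle

\section{Introduction}

This paper shows that smooth solutions of incompressible Hookean elastodynamics can become singular in finite time in four space dimensions, without external force or boundary.

We first recall the equations. Let $X(t,y)=y+Y(t,y)$ be the flow map in Lagrangian coordinates $y\in\R^n$. A Hookean motion is a critical point of $\frac12\iint(|\partial_tX|^2-|\nabla X|^2)$ among volume preserving maps. With $\Box=\partial_t^2-\Delta$ and a pressure $p$, it solves
\begin{equation}\label{ela}
(\nabla X)^T\Box X=-\nabla p,\qquad \det\nabla X=1,\qquad (Y,\partial_tY)|_{t=0}=(f,g).
\end{equation}
The scaling $Y\mapsto\lambda^{-1}Y(\lambda t,\lambda y)$ preserves \eqref{ela}. The critical Sobolev exponent is $\frac n2+1$, so the energy is supercritical in every dimension.

Small, regular and localized data give global solutions. This is due to Sideris--Thomases \cite{ST} for $n=3$. For $n=2$ it is due to Lei \cite{Lei}, following Lei--Sideris--Zhou \cite{LSZ}; see also Wang \cite{Wang}. Rough local solutions were studied by Andersson--Kapitanski \cite{AK} and H.~Zhang \cite{Zh}. Using the spaces of Candy--Herr \cite{CH}, Z.~Zhang and Zhou \cite{ZZ} proved global well-posedness for small data in $\dot B^{n/2+1}_{2,1}\times\dot B^{n/2}_{2,1}$, for all $n\ge2$. These works leave open whether large smooth solutions stay smooth. We answer this negatively in dimension four.

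\begin{theorem}\label{main}
Let $n\in\{4,8,12,\dots\}$. There exist $f,g\in C_c^\infty(\R^n;\R^n)$ and $T<\infty$ such that \eqref{ela} has a solution $Y,p\in C^\infty([0,T)\times\R^n)$, supported in a fixed ball, with
\[
\limsup_{t\to T}\|\partial_tY(t)\|_{L^\infty}=\limsup_{t\to T}\|\nabla Y(t)\|_{L^\infty}=\infty .
\]
A smooth solution with the same blow-up exists on $\mathbb T^n$ for every $n\ge4$.
\end{theorem}

Smooth $H^\infty$ solutions are unique, by the usual $L^2$ estimate for differences in Eulerian variables. Hence the smallness assumption in \cite{ZZ} cannot be removed in these dimensions. By scaling, the data on $\R^n$ can be taken arbitrarily small in $H^s\times H^{s-1}$ for any $1\le s<\frac n2+1$, with $T$ arbitrarily small.

The analogy between \eqref{ela} and wave maps, used in \cite{Zh,ZZ} at the level of null forms, becomes exact on the following class. Identify $\R^{4m}$ with $\mathbb H^m$ and put
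\begin{equation}\label{twist}
X(t,y)=y\,\bigl(U_1+U_2\mathbf i+U_3\mathbf j\bigr)(t,|y|),\qquad U=(U_1,U_2,U_3)\in\Sp^2 .
\end{equation}
These are time dependent versions of the generalised twists of Shahrokhi-Dehkordi and Taheri \cite{SDT}. We will see that \eqref{twist} solves \eqref{ela} when $U$ is a radial wave map in dimension $d=n+2$. Theorem \ref{main} then follows from the next result.

\begin{theorem}\label{wm}
For every $d\ge6$ there is a smooth wave map $U:[0,1)\times\R^d\to\Sp^2$, depending only on $t$ and the radius $r$ and equal to $(1,0,0)$ for $r\ge3$, such that
\[
\limsup_{t\to1}\|r\,\partial_tU(t)\|_{L^\infty}=\limsup_{t\to1}\|r\,\partial_rU(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

For $d=2$, radial wave maps into spheres are globally regular; see Christodoulou--Tahvildar-Zadeh \cite{CT}, Struwe \cite{Str} and Zhou \cite{Zhou}. The self-similar singularities of Shatah \cite{Sha} and Cazenave--Shatah--Tahvildar-Zadeh \cite{CST} are equivariant. They depend on the angle and cannot be used in \eqref{twist}. We know of no earlier example of radial blow-up.

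We do not settle the cases $n=2,3$. The ansatz \eqref{twist} needs two anticommuting complex structures, and $n=4$ is the first dimension where they exist. We make no claim about the stability of the singularity.

The proof is an infinite cascade. A large free wave $\phi$ gives a wave map running along the equator. To first order the latitude $\eta$ solves $\Box\eta+(\phi_t^2-\phi_r^2)\eta=0$. An incoming signal $e^{\sigma(t+r)}$ is amplified where $\mathrm d\phi$ is spacelike and damped where it is timelike. It can therefore be exponentially small both far out and near the axis, and matter only near one radius. There it emits, at second order, an incoming equatorial wave. This wave focuses with the gain $\sigma^{(d-1)/2}$ and becomes a stronger copy of $\phi$ at the scale $1/\sigma$.

The general scheme, in which each layer amplifies a tiny seed of the next, comes from the work of C\'ordoba--Mart\'inez-Zoroa \cite{CM} on the Euler equations. It was used for unforced Euler blow-up in \cite{OAI,ABC}. The amplifiers there are fluid instabilities. Ours is closer to the advancement of pulses in inverted optical media \cite{Chi}.

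Section 2 fixes the notations. Section 3 collects facts on radial wave maps and states the iteration step. Section 4 introduces the function spaces and proves the linear estimates. Section 5 proves the iteration step, and Section 6 proves the two theorems.

\section{Notations}

Fix $d\ge6$ and let $a=\frac{d-1}2\ge\frac52$. The constants $c,C>0$ and those implicit in $\lesssim$ and $\sim$ depend only on $d$, unless a subscript says otherwise. We write $\jb r=(1+r^2)^{1/2}$. In Sections 2--5,
\[
\Box=\partial_t^2-\partial_r^2-\tfrac{2a}r\partial_r,\qquad \nabla=(\partial_t,\partial_r),\qquad \partial_\pm=\partial_t\pm\partial_r,
\]
and $Q_0(u,v)=\frac12(\partial_+u\,\partial_-v+\partial_-u\,\partial_+v)$.

Let $s=t+r$, and let $\CC=\{r\ge0,\ s\le0\}$ be the backward light cone. For a function of $(s,r)$, a prime denotes the $r$-derivative at fixed $s$. Thus
\begin{equation}\label{box}
\partial_+u=2\partial_su+u',\quad \partial_-u=-u',\quad -\Box u=u''+\tfrac{2a}ru'+2\partial_s\bigl(u'+\tfrac aru\bigr).
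\end{equation}

The wave maps equation is $\Box U=-Q_0(U,U)U$. In the angles $W=(\phi,\eta)$, where $U=(\cos\eta\cos\phi,\cos\eta\sin\phi,\sin\eta)$, it reads
\begin{equation}\label{ang}
\mathcal F(W):=\Bigl(\Box\phi-2\tan\eta\,Q_0(\eta,\phi),\ \ \Box\eta+\tfrac12\sin2\eta\,Q_0(\phi,\phi)\Bigr)=0 .
\end{equation}
For $|\eta|\le1$, the coefficients of order zero and one in the linearization of \eqref{ang} are bounded by constant multiples of
\[
\sa[W]=|Q_0(\phi,\phi)|+|\nabla\eta||\nabla\phi|,\qquad \sbb[W]=|\eta||\nabla W| .
\]

\section{Radial wave maps}

\subsection{Solving from the axis}
We treat $r$ as the evolution variable.

\begin{lemma}\label{energy}
Let $D$ be $C^1$ on $\CC\cap\{r\le r_1\}$ and $C^2$ for $r>0$. Assume that $D$ and its derivatives decay exponentially as $s\to-\infty$, that $\nabla D=0$ at $r=0$, and that
\[
|\Box D|\le\sa(r)|D|+\sbb(r)|\nabla D|+\sum_if_i(r)e^{\lambda_is},\qquad\lambda_i\ge1,
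\]
with bounded $\sa,\sbb,f_i\ge0$. Then $\mathcal E(s,r)=\|\nabla D(\cdot,r)\|_{L^2(t\le s-r)}$ satisfies
\[
\mathcal E(s,r)\le e^{\int_0^r\sbb}\sum_ie^{\lambda_is}\int_0^rf_i(\rho)\exp\Bigl(\lambda_i^{-1}\int_\rho^r\sa\Bigr)\dd\rho .
\]
\end{lemma}
\begin{proof}
Integrating by parts in $t$,
\[
\tfrac12(\mathcal E^2)'=-\int\Bigl(D_r\cdot\Box D+\tfrac{2a}r|D_r|^2\Bigr)\dd t-\tfrac12|\partial_-D|^2\big|_{t=s-r}\le\mathcal E\,\|\Box D\|_{L^2(t\le s-r)} .
\]
Minkowski's inequality gives $\|D\|_{L^2(t\le s-r)}\le\int_{-\infty}^s\mathcal E$. Hence
\[
\mathcal E'\le\sa\int_{-\infty}^s\mathcal E+\sbb\,\mathcal E+\sum_if_ie^{\lambda_is}.
\]
The asserted bound is a supersolution. Apply Gronwall's inequality to the supremum in $s$ of $e^{-\mu s}$ times the positive part of the difference, with $\mu>0$ small.
\end{proof}

\begin{lemma}\label{side}
Let $\gamma:(-\infty,0]\to\Sp^2$ be smooth with bounded derivatives. There is a unique smooth radial wave map $U$ on $\CC$ with $U(t,0)=\gamma(t)$. The value $U(t,r)$ depends only on $\gamma|_{[t-r,t+r]}$, and for every $i\ge0$
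\[
|\partial_t^i\nabla U|\le C_i\bigl(\jb r(1+\|\dot\gamma\|_{C^i})\bigr)^{C_i}.
\]
\end{lemma}
\begin{proof}
We argue along characteristics, as in Gu \cite{Gu}. Let $\mathbf D$ be the covariant derivative and $V^i_\pm=\mathbf D_t^i\partial_\pm U$. The equation is $\mathbf D_\mp V^0_\pm=\frac ar(V^0_+-V^0_-)$. After commuting with $\mathbf D_t^i$, the right side becomes $\frac ar(V^i_+-V^i_-)+P_i^\pm$. Here $P_0^\pm=0$, and $P_i^\pm$ is a sum of curvature terms, cubic in the $V^l_\pm$ with $l<i$. So, along the respective characteristics,
\[
\frac{\mathrm d}{\mathrm dr}|V^i_\pm|\le\frac ar\bigl(|V^i_\mp|-|V^i_\pm|\bigr)+|P_i^\pm| .
\]
Therefore $\max_\pm\sup_t|V_\pm^i|$ increases at rate at most $\max_\pm\sup_t|P^\pm_i|$. Induction on $i$ gives the stated bounds.

Extend $\gamma$ to $\R$, and solve for $r\ge\epsilon$ with $(U,U_r)=(\gamma,0)$ at $r=\epsilon$. The bounds make these solutions global and are uniform in $\epsilon$. A subsequence converges as $\epsilon\to0$ to a solution on $r>0$ with trace $\gamma$ and with every $\partial_t^i\nabla U$ locally bounded. It is thus a weak solution across the axis. Elliptic regularity for $\Delta\partial_t^iU=\partial_t^i(U_{tt}+Q_0(U,U)U)$ shows that it is smooth. The energy identity of Lemma \ref{energy}, taken over the intervals $|t-t_0|\le r_0-r$, gives uniqueness and the domain of dependence.
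\end{proof}

\subsection{Equatorial solutions and the profile}
Let $\mathrm d\omega$ be the uniform probability measure on $\Sp^{d-1}$. If $\gamma$ has angles $(h,0)$ on $[t-r,t+r]$, then $W(t,r)=(\phi,0)$, where $\phi=\int h(t+r\omega_1)\dd\omega$ is the free wave with trace $h$. If $\dot h=H$, then $\partial_\pm\phi$ equals
\begin{equation}\label{Phi}
\Phi_\pm(s,r)=\int(1\pm\omega_1)H\bigl(s-r(1-\omega_1)\bigr)\dd\omega .
\end{equation}
Put
\[
A(\rho)=\int e^{-\rho(1-\omega_1)}\dd\omega,\qquad B_\pm(\rho)=\int(1\pm\omega_1)e^{-\rho(1-\omega_1)}\dd\omega .
\]
The variable $\tau=1-\omega_1$ has density proportional to $(\tau(2-\tau))^{a-1}$. Substituting $z=\rho\tau$ shows that $\rho^aA$ is a multiple of $\int_0^{2\rho}e^{-z}z^{a-1}(2-z/\rho)^{a-1}\dd z$, with similar formulas for $B_\pm$. Hence
\begin{equation}\label{mono}
\rho^aA,\quad \rho^aB_+,\quad \rho^{a+1}B_-\quad\text{increase to finite positive limits},
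\end{equation}
and $b=\frac{\mathrm d}{\mathrm d\rho}\log(\rho^aA)$ satisfies $0\le b\lesssim\rho^{-1}\jb\rho^{-1}$.

Write $Q=\Phi_+\Phi_-$ and $Q^0(r)=Q(0,r)$. We say that $H$ has \emph{property} (P) if for some $r_*,c>0$
\begin{gather*}
Q^0>0\ \text{on }[0,r_*),\qquad \Phi_-(0,r_*)=0,\qquad (Q^0)'(r_*)<0,\\
\Theta(r):=\int_{r_*}^rQ^0\le-c\min\bigl(1,(r-r_*)^2\bigr)\quad\text{for all }r .
\end{gather*}
In particular $\Phi_+(0,r_*)\ne0$. Property (P) persists, with uniform constants, under perturbations of $\Phi_\pm(0,\cdot)$ that are small in $C^1\cap L^2$. It is also invariant under scaling of $H$ and of $t$.

The second order emission will always have the form \eqref{Hstar} below. The next lemma is what allows the cascade to repeat.

\begin{lemma}\label{profile}
There are a finite set $E$ of positive integers and real numbers $c_k$, $k\in E$, such that
\begin{equation}\label{Hstar}
H_*(t)=\sum_{k,l\in E}c_kc_l\,\Gamma_{kl}\,e^{(k+l)t},\qquad \Gamma_{kl}=(k+l)^{a+1}\Bigl(\frac1k+\frac1l\Bigr)^{-5/2},
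\end{equation}
has property {\rm(P)}.
\end{lemma}
\begin{proof}
First take $H=e^{2t}-\kappa e^t$ with $\kappa=2^{-a-1/2}$. Then $\Phi_\pm(0,r)=B_\pm(2r)-\kappa B_\pm(r)$, and $\Phi_+>0$ by \eqref{mono}. The function $B_-(e^v)$ is a multiple of
\[
\int\exp(-e^{v+z})\,e^{(a+1)z}(2-e^z)_+^{a-1}\dd z .
\]
The integrand is log-concave in $(v,z)$. By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pre}, $\log B_-(e^v)$ is concave. It is analytic and not affine, so its derivative is strictly decreasing. Thus $B_-(2r)/B_-(r)$ has negative derivative for $r>0$, and it decreases from $1$ to $2^{-a-1}<\kappa$. So $\Phi_-(0,\cdot)$ has exactly one zero, which is simple, and (P) holds.

Now take $E=\{1,q-1,2q-1\}$ with $q$ large. Put $c_1=1$ and
\[
2c_{2q-1}\Gamma_{1,2q-1}=q^{a-7/4},\qquad 2c_{q-1}\Gamma_{1,q-1}=-\kappa q^{a-7/4}.
\]
Both $c_{q-1}$ and $c_{2q-1}$ are $O(q^{-11/4})$. Therefore
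\[
q^{7/4-a}H_*(t/q)=e^{2t}-\kappa e^t+O(q^{-3/4})e^{2t/q}+\sum_{i=1}^3O(q^{-1/4})e^{z_it},
\]
with $z_i\in[1,4]$. The error terms change $\Phi_\pm(0,\cdot)$ by $O(q^{-1/4})$ in $C^1\cap L^2$.
\end{proof}

We fix $H_*$, set $c_k=0$ for $k\notin E$, and let $k_*=\max E$.

\subsection{The iteration step}
To a large number $N$ we attach the parameters
\begin{gather*}
\sigma=N^{19/4},\qquad M=(2N\sigma)^{1/2},\qquad R=N^{1/4},\qquad J=\sigma^{1/5}=N^{19/20},\\
Z=\lfloor N^{2/3}\rfloor,\qquad K=\lfloor N^{11/10}\rfloor,\qquad L=N^{11/5}.
\end{gather*}
From now on a curve $\gamma$ is identified with its pair of angles. The constant $\varepsilon_0>0$ below is fixed in Section 4.

\begin{definition}
A curve $\gamma$ as in Lemma \ref{side}, with wave map $U$ and angles $W$, is \emph{$(N,r_1)$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] On $[-3R,0]$ we have $\gamma=(h,0)$ and $\dot h=\pm MH$. The function $H$ extends holomorphically to $\{-3R\le\operatorname{Re}t\le1,\ |\operatorname{Im}t|\le1\}$, and there
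\[
|H-H_*|\le\varepsilon_0e^{\operatorname{Re}t}+N^{-2}.
\]
\item[(A2)] On the strip $\{-1\le s\le0,\ r\le r_1\}$,
\[
\int_{R/2}^{r_1}\sup_s\sa[W]\dd r\le\sigma,\qquad \sup|\eta|+\int_0^{r_1}\sup_s\sbb[W]\dd r\le1-N^{-1}.
\]
\item[(A3)] $\|\dot\gamma\|_{C^1}\le M^2$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{step}
Let $N$ be large, $R\le r_1\le e^{N^{1/10}}$, and let $\gamma$ be $(N,r_1)$-admissible. There is a curve $\tilde\gamma$, with wave map $\tilde U$, such that
\begin{enumerate}
\item $\tilde\gamma=\gamma$ for $t\le-3K/\sigma$, and $\|\tilde\gamma-\gamma\|_{C^i}\lesssim_iM\sigma^i$ for all $i$;
\item $|\tilde U-U|\le e^{-N^{1/3}}$ on $\CC\cap\{R\le r\le r_1\}$;
\item $\tilde\gamma(\cdot/\sigma)$ is $(2N,\sigma r_1)$-admissible.
\end{enumerate}
\end{proposition}

\section{Function spaces}

Fix an admissible $\gamma$. By the symmetry $\phi\mapsto-\phi$ we may take the plus sign in (A1). On $\{-1\le s\le0,\ r\le R\}$ we then have $W=(\phi,0)$ and $\partial_\pm\phi=M\Phi_\pm$, with $\Phi_\pm$ given by \eqref{Phi}.

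The functions $\Phi_\pm$ are holomorphic in $|s|\le1$, where $|\Phi_\pm|\lesssim\jb r^{-2}$. By Cauchy's estimates for $H$, each $r$-derivative of $\Phi_\pm(0,r)$ obeys the same bound. We fix $\varepsilon_0$ so small that (P) holds on $[0,R]$, with uniform constants, for every admissible $\gamma$ and all large $N$. The objects $r_*$ and $\Theta$ refer to this $H$, and we put $r_0=r_*/2$.

\subsection{Weights and norms}
Let $\theta_k=1/k$ for $k\le k_*$, and
\[
\theta_k=\frac1{k_*}\Bigl(1-\frac{k-k_*}{2Z}\Bigr)\qquad\text{for }k_*<k\le Z.
\]
Then $\theta_k\ge\max(1/k,c)$ and $\theta_{k-1}-\theta_k\ge c/Z$. For $1\le k\le Z$ define
\[
w_k(r)=\begin{cases}e^{N\theta_k\Theta(r)},&r\le r_*,\\ e^{N\Theta(r)/k},&r\ge r_*,\end{cases}\qquad \bar w_k(r)=\sup_{r\le\rho\le R}w_k(\rho).
\]
Both weights are at most $1$ and have logarithmic derivative $O(N)$. Property (P) gives
\begin{align}
&w_k\le w_{k+1},\qquad w_ke^{-N\Theta/k}\ \text{is nondecreasing in }r,\label{w1}\\
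&w_k\le e^{-cN},\qquad w_{k-1}\le e^{-cN/Z}w_k\qquad(r\le r_0),\label{w2}\\
&e^{-k}\bar w_k\le e^{-k-cN/k}\le e^{-2\sqrt{cN}}\qquad(r\ge R/2).\label{w3}
\end{align}
We also put $\nu_k=N\jb r^{-2}+k\sigma\jb{k\sigma r}^{-2}$, so that $\int\nu_k\dd r\lesssim N$.

Let $x=\sigma s$. For a power series $g=\sum g_{(i)}x^i$ let $|g|_L=\sum|g_{(i)}|L^i$. This norm is submultiplicative. On the space $\mathcal P$ of polynomials of degree at most $K$,
\begin{equation}\label{dx}
|\partial_xg|_L\le\frac KL|g|_L,\qquad \frac{NK}L\le N^{-1/10}.
\end{equation}
As series in $x$, the coefficients satisfy
\begin{equation}\label{coef}
|\Phi_\pm(s,r)-\Phi_\pm(0,r)|_L\lesssim\frac L\sigma\jb r^{-2},\qquad \delta:=\frac{NL}\sigma=N^{-31/20}.
\end{equation}
For $g\in C^1([0,R];\mathcal P)$ define
\[
\|g\|_k=\sup_r\frac{|g|_L+|g'|_L/\nu_k}{w_k},
\]
and define $\|g\|_k^*$ in the same way with $\bar w_k$. For a series $f=\sum_k[f]_k(x,r)e^{kx}$, the operator $\Pi$ discards all terms with $k>Z$ or with degree above $K$.

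\subsection{Linear estimates}
Let $A_k(r)=c_a(k\sigma)^aA(k\sigma r)$, where $c_a$ is chosen so that $r^aA_k\to1$ as $r\to\infty$. Then $A_ke^{kx}$ is a free wave. For $r\ge r_0$ we have $r^aA_k=1+O(\sigma^{-1})$ and $|A_k'|\lesssim A_k$. Put $b_k(r)=k\sigma\,b(k\sigma r)$. By \eqref{box},
\begin{gather*}
\Box(A_kg\,e^{kx})=-2\sigma A_ke^{kx}\mathcal L_kg,\\
\mathcal L_kg=\frac{(m_kg')'}{2\sigma m_k}+\partial_x(g'+b_kg),\qquad m_k=r^{2a}A_k^2e^{2k\sigma r}.
\end{gather*}
We always solve $\mathcal L_kg=S$ in the integrated form
\begin{equation}\label{int}
g'=\frac1kT_k\bigl[S-\partial_x(g'+b_kg)\bigr],\qquad T_ku(r)=\frac{2k\sigma}{m_k(r)}\int_0^rm_ku .
\end{equation}
Since $b_k\approx a/r$ near $r=0$, this gives $g'(0)=-\sigma\partial_xg(0)$. Also $A_k'(0)=-k\sigma A_k(0)$. Consequently $A_kg\,e^{kx}$ has vanishing $r$-derivative, at fixed $t$, on the axis.

For $\rho\le r$, \eqref{mono} gives $m_k(\rho)/m_k(r)\le e^{-2k\sigma(r-\rho)}$, and also
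\[
\frac{m_k(\rho)}{m_k(r)}\lesssim e^{-2k\sigma(r-\rho)}\Bigl(\frac{\min(1,k\sigma\rho)}{\min(1,k\sigma r)}\Bigr)^{2a}.
\]
Integrating these bounds, for $w\in\{1,w_k,\bar w_k\}$ we obtain
\begin{equation}\label{T}
\begin{gathered}
T_k(\jb r^{-2}w)\lesssim\jb r^{-2}w,\qquad T_k(\nu_kw)+T_k(b_kw)\lesssim\nu_kw,\\
\int|T_ku|\dd r\lesssim\int\min(1,k\sigma r)|u|\dd r .
\end{gathered}
\end{equation}
Finally, $m_k'/m_k=2k\sigma+2b_k$ gives $1-T_k1=T_kb_k/(k\sigma)$.

\begin{lemma}\label{lin}
Let $1\le k\le Z$ and $S\in C([0,R];\mathcal P)$.
\begin{enumerate}
\item The problem $\mathcal L_kg=N\Pi(Qg)+S$, $g(0)=0$, has a solution with
\[
\|g\|_k\lesssim\frac Nk\sup_r\frac{|S|_L}{\nu_kw_k}.
\]
If $k\le k_*$, the problem with $S=0$ and $g(0)=w_k(0)$ has a solution with $\|g-w_k\|_k\lesssim\delta$.
\item The problem $\mathcal L_kp=S$, $p(R)=0$, has a unique solution, and
\[
\|p\|_k^*\lesssim\frac Nk\sup_r\frac{|S|_L}{\nu_k\bar w_k},\qquad |p(0)|_L\lesssim\frac1k\int_0^R|S|_L\dd r .
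\]
If $S$ does not depend on $x$, then $p(0)=-\frac1k\int_0^RT_kS\dd r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write \eqref{int} as $g'-\frac NkQ^0g=\mathcal Kg+\frac1kT_kS$, where
\[
k\mathcal Kg=N(T_k-1)(Q^0g)+NT_k\Pi\bigl((Q-Q^0)g\bigr)-T_k\partial_x(g'+b_kg).
\]
For any $u$, Fubini's theorem gives
\[
|(T_k-1)u|\le(1-T_k1)|u|+\int_0^re^{-2k\sigma(r-\rho)}|u'(\rho)|\dd\rho .
\]
So the first term of $k\mathcal Kg$ is $O(N/\sigma)\nu_kw_k\|g\|_k$. By \eqref{dx}, \eqref{coef} and \eqref{T}, the second and third obey the same bound with the factors $L/\sigma$ and $K/L$. The third vanishes if $g$ does not depend on $x$.

By \eqref{w1}, if $g'-\frac NkQ^0g=e$, $g(0)=0$ and $|e|_L\le\nu_kw_k$, then $|g|_L\le w_k\int\nu_k$. Hence $\|g\|_k\lesssim N$. Since $NK/L\ll1$, a Neumann series gives the first claim.

For $k\le k_*$ we have $w_k'=\frac NkQ^0w_k$ and $|\mathcal Kw_k|_L\lesssim(L/\sigma)\nu_kw_k$. This gives the second claim.

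(2) Use $p=-\int_r^Rp'$. Since $\bar w_k$ is nonincreasing, $|p'|_L\le\nu_k\bar w_k$ implies $\|p\|_k^*\lesssim N$. A Neumann series again applies. The last bound in \eqref{T}, together with $\int\min(1,k\sigma r)b_k\lesssim1$, gives
\[
\int|p'|_L\lesssim\frac1k\int|S|_L+\frac KL\Bigl(\int|p'|_L+\sup|p|_L\Bigr).
\]
The last term is absorbed. The final statement is immediate from \eqref{int}.
\end{proof}

The following integral measures the emission.

\begin{lemma}\label{lap}
Let $F(r)=r^a\Phi_+(0,r)$ and
\[
\Lambda=-a(2a-1)\,r_*^{2a-2}F(r_*)^{-3}\bigl(2\pi/|\Theta''(r_*)|\bigr)^{1/2}.
\]
Then $|\Lambda|\sim1$, and for $\mu\sim N$
\[
\int_{r_0}^{R/2}r^{-a}\Phi_-(0,r)e^{\mu\Theta}\dd r=\Lambda\mu^{-5/2}\bigl(1+O(N^{-1/2})\bigr).
\]
\end{lemma}
\begin{proof}
Up to $O(e^{-cN})$ we may restrict to a fixed neighbourhood of $r_*$ where $F\ne0$. The equation $\Box\phi=0$ gives $F'=ar^{a-1}\Phi_-$. Since $\Theta'=\Phi_+\Phi_-$, we have $r^{-a}\Phi_-=\Theta'/F$ and $F'=ar^{2a-1}\Theta'/F$. Two integrations by parts give, up to $O(e^{-cN})$,
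\[
\int\frac{\Theta'}Fe^{\mu\Theta}=\frac a\mu\int\frac{r^{2a-1}}{F^3}\Theta'e^{\mu\Theta}=-\frac a{\mu^2}\int\Bigl(\frac{r^{2a-1}}{F^3}\Bigr)'e^{\mu\Theta}.
\]
Now use $F'(r_*)=0$ and Laplace's method.
\end{proof}

\section{Proof of Proposition \ref{step}}

Let $\tilde M=2^{23/8}M$, $\tilde R$ and $\tilde\sigma$ be the parameters attached to $2N$. Define the amplitude $\alpha>0$ by
\begin{equation}\label{alpha}
\tfrac12c_a|\Lambda|M\alpha^2\sigma^aN^{-5/2}=\tilde M .
\end{equation}
Put $\varepsilon=N/\sigma=N^{-15/4}$. Since $a\ge\frac52$,
\begin{equation}\label{small}
N^{-C}\le\alpha\lesssim N^{-75/16},\qquad \sigma Z\alpha^2\lesssim\varepsilon,\qquad \sigma Z\alpha\le M,\qquad \alpha M\lesssim N^{-29/16}.
\end{equation}

\subsection{The truncated system}
The pair $(\phi+\psi,\eta)$ solves \eqref{ang} if $\Box\eta=-M^2Q\eta-\mathcal N_1$ and $\Box\psi=\mathcal N_2$, where
\begin{align*}
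\mathcal N_1&=\bigl(\tfrac12\sin2\eta-\eta\bigr)M^2Q+\tfrac12\sin2\eta\,Q_0(2\phi+\psi,\psi),\\
\mathcal N_2&=2\tan\eta\,Q_0(\eta,\phi+\psi)=:M\Phi_-\partial_s(\eta^2)+\mathcal R .
\end{align*}
We look for
\[
\eta=\sum_{k=1}^ZA_kg_ke^{kx},\qquad \psi=\sum_{k=2}^ZA_kp_ke^{kx},\qquad g_k,p_k\in C^1([0,R];\mathcal P),
\]
solving these equations with $\Pi$ applied to the right sides. That is,
\begin{equation}\label{sys}
\mathcal L_kg_k=N\Pi(Qg_k)+\frac{[\Pi\mathcal N_1]_k}{2\sigma A_k},\qquad \mathcal L_kp_k=S_k:=-\frac{[\Pi\mathcal N_2]_k}{2\sigma A_k}.
\end{equation}
We impose $g_k(0)=\alpha c_kw_k(0)$ and $p_k(R)=0$. The terms $[\mathcal N_1]_k$ and $[\mathcal N_2]_k$ involve only indices below $k$. So Lemma \ref{lin} determines $g_k$ and $p_k$ recursively.

\begin{lemma}\label{nl}
We have
\begin{equation}\label{bd}
\sum_ke^{2k}\|g_k\|_k\lesssim\alpha,\qquad \sum_ke^{2k}\|p_k\|_k^*\lesssim M\alpha^2 .
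\end{equation}
Moreover $g_k=\alpha c_kw_k+g_k^{(1)}+g_k^{(2)}$, where $g^{(1)}_k=0$ for $k\notin E$,
\[
\|g_k^{(1)}\|_k\lesssim\delta\alpha,\qquad \sum_ke^{2k}\|g_k^{(2)}\|_k\lesssim N\varepsilon\alpha .
\]
\end{lemma}
\begin{proof}
Write $f_k\prec B_k$ if $|f_k|_L\le\mathfrak c_kB_k$ for numbers $\mathfrak c_k\ge0$ with $\sum e^{2k}\mathfrak c_k\lesssim1$. This class of sequences is closed under convolution. Assume \eqref{bd} for the indices already constructed.

For $r\ge r_0$ we have $A_k\sim r^{-a}$ and $\nu_k\lesssim N$. Using \eqref{small},
\begin{gather*}
[\eta]_k\prec\alpha r^{-a}w_k,\qquad [\eta']_k\prec N\alpha r^{-a}w_k,\\
[\partial_s\eta]_k\prec k\sigma\alpha r^{-a}w_k,\qquad [\nabla\psi]_k\prec\varepsilon Mr^{-a}.
\end{gather*}
Each monomial in $\mathcal N_1$ or $\mathcal N_2$ contains a factor from $\eta$ of index $l<k$, and $w_l\le w_k$. By \eqref{box}, the terms of $\mathcal R$ are those in which $\partial_s\eta$ is replaced by $\eta'$, or $\phi$ by $\psi$, or $\eta$ by $\tan\eta-\eta$. Each replacement gains a factor $O(\varepsilon)$. Hence
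\begin{equation}\label{src}
\begin{gathered}
\frac{[\mathcal N_1]_k}{\sigma A_k}\prec\varepsilon\alpha N\jb r^{-2}w_k,\qquad \frac{[\mathcal R]_k}{\sigma A_k}\prec k\varepsilon M\alpha^2\jb r^{-2}w_k,\\
\frac{[M\Phi_-\partial_s(\eta^2)]_k}{\sigma A_k}\prec kM\alpha^2\jb r^{-2}w_k .
\end{gathered}
\end{equation}

For $r\le r_0$ the function $\psi$ is large. However, $A_k$, $A_k^{-1}$, $|A_k'|$ and $\nu_k$ are all at most $N^C$. Also $[\eta]_k\prec e^{-cN}$ by \eqref{w2}, so the series for $\sin$ and $\tan$ converge. The left sides in \eqref{src} are therefore $\prec N^Cw_{k-1}$. By \eqref{w2} this is at most $N^Ce^{-cN^{1/3}}w_k$, so \eqref{src} holds here too.

Let $\alpha c_kw_k+g_k^{(1)}$ be the homogeneous solution from Lemma \ref{lin}(1), and let $g_k^{(2)}$ be the remainder. Lemma \ref{lin} and \eqref{src} give the stated bounds for $g^{(1)}$, $g^{(2)}$ and $p$. The constant assumed for $p$ enters only through terms carrying the factor $\varepsilon$. Since $N\varepsilon\ll1$, the induction on $k$ closes.
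\end{proof}

\subsection{The emitted wave}
The main part of $S_k$ is
\[
S_k^0=-\frac{kM\alpha^2}2\,\Phi_-(0,r)\sum_{l+l'=k}c_lc_{l'}\frac{A_lA_{l'}}{A_k}w_lw_{l'} .
\]
We estimate $k^{-1}\int|S_k-S_k^0|_L\dd r$ in the sense of $\prec$. The region $r\le r_0$ is exponentially small. Elsewhere there are three contributions.
\begin{itemize}
\item The $s$-dependence of $\Phi_-$ contributes $M\alpha^2\delta/N$, by \eqref{coef}.
\item The terms $g^{(1)}$ contribute $M\alpha^2\delta/N$. Indeed $\Phi_-(0,r_*)=0$, so (P) gives $\int|\Phi_-(0,r)|w_lw_{l'}\dd r\lesssim N^{-1}$ for $l,l'\in E$.
\item The terms $g^{(2)}$ and $\mathcal R$ contribute $M\alpha^2N\varepsilon$.
\end{itemize}
The total is $M\alpha^2N^{-51/20}$.

For $r_0\le\rho\le R/2$ we have $\int_\rho^R2k\sigma\,m_k(\rho)/m_k(r)\dd r=1+O(\sigma^{-1})$ and $A_lA_{l'}/A_k=\rho^{-a}(1+O(\sigma^{-1}))$. Outside this range $S_k^0$ is exponentially small. Lemma \ref{lin}(2), and Lemma \ref{lap} with $\mu=N(1/l+1/l')$, now give
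\[
p_k(0)-\tfrac12\Lambda M\alpha^2N^{-5/2}\sum_{l+l'=k}c_lc_{l'}\Bigl(\frac1l+\frac1{l'}\Bigr)^{-5/2}\prec M\alpha^2N^{-51/20}.
\]
Recall that $A_k(0)=c_a(k\sigma)^a$. By \eqref{Hstar} and \eqref{alpha},
\begin{equation}\label{child}
\partial_x\psi|_{r=0}=\pm\tilde M\Bigl(H_*(x)+\sum_{k=2}^Ze_k(x)e^{kx}\Bigr),\qquad \sum_ke^k|e_k|_L\lesssim N^{-1/20},
\end{equation}
where $e_k\in\mathcal P$.

Every $g\in\mathcal P$ satisfies $|g(x)|\le|g|_Le^{K|x|/L}\le|g|_Le^{|x|/2}$. Therefore $|\partial_x^i\psi|_{r=0}|\lesssim_iMe^x$ for $x\le0$. Let $\psi^\flat$ be the free wave with the same trace as $\psi$. By \eqref{Phi} and \eqref{mono},
\begin{equation}\label{flat}
|\partial_+\psi^\flat|\lesssim M\sigma e^x\jb{\sigma r}^{-a},\qquad |\partial_-\psi^\flat|\lesssim M\sigma e^x\jb{\sigma r}^{-a-1}.
\end{equation}
For $r\le r_0$, the coefficients of $\eta$, $\Box\eta$ and $\Box\psi=\Pi\mathcal N_2$ are $\prec e^{-cN}$. Apply Lemma \ref{energy} to $\psi-\psi^\flat$ and to its time derivatives. For $u\in\{\eta,\ \psi-\psi^\flat\}$ we get
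\begin{equation}\label{inner}
|u|+|\nabla u|+|\partial_t\nabla u|+|\Box u|\le e^{-cN}\qquad\text{on }\CC\cap\{r\le r_0\}.
\end{equation}

\subsection{Cutting off}
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Put
\[
\chi_0=\chi\Bigl(\frac{\sigma t+\jb{\sigma r}}K\Bigr)\chi\Bigl(-\frac{2r}R\Bigr),\qquad \zeta=\chi\Bigl(\frac{\sigma t}J\Bigr).
\]
On the strip $\{-1\le s\le0,\ r\le r_1\}$ define
\[
W^a=W+\chi_0\bigl(\psi-\zeta(\psi-\psi^\flat),\ (1-\zeta)\eta\bigr).
\]
Let $\tilde\gamma=W^a|_{r=0}$, extended by $\gamma$ for $t\le-1$. Statement (1) of the proposition follows from \eqref{child}, \eqref{bd} and \eqref{w2}.

We have $W^a=W$ for $x\le-3K$ and for $r\ge R$. In the triangle
\[
\triangle=\CC\cap\{t-r\ge-J/\sigma\}
\]
we have $W^a=(\phi+\psi^\flat,0)$, which is an exact solution. By Lemma \ref{side}, $W^a$ gives the angles of $\tilde U$ both in $\triangle$ and for $x\le-3K$.

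The residual is supported in $\{x\ge-3K,\ r\le R\}$, and it satisfies
\begin{equation}\label{res}
|\mathcal F(W^a)|\le N^C\Bigl(e^{-K/2}e^{x/2}+e^{-2Z}e^{Zx}+e^{-c\sqrt N}e^{x/2}\mathbf 1_{r\ge R/2}+e^{-cN}\mathbf 1_{x\ge-2J}\Bigr).
\end{equation}
To see this, note that by \eqref{bd} the untruncated right sides $f$ obey $\sum_ke^{2k}|[f]_k|_L\le N^C$. Since $|x|\le3K\le L/e$, the terms of degree above $K$ contribute $N^Ce^{-K}e^x$. The terms with $k>Z$ contribute $N^Ce^{-2Z}e^{Zx}$. Where the first factor of $\chi_0$ is not $1$, we have $x\le-K$, and the residual is at most $N^Ce^x$. Where the second factor is not $1$, we use \eqref{w3}. On the support of $\zeta$ in $\CC$ we have $x\ge-2J$ and $r\le2J/\sigma$, and we use \eqref{inner}.

Next we bound the coefficients. For $r\le r_0$ use \eqref{flat} and \eqref{inner}. For $r_0\le r\le R$ use \eqref{bd} and \eqref{small}. This gives, for $r\le R$,
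\begin{equation}\label{ab}
\begin{gathered}
\sa[W^a]\lesssim M^2\Bigl(\jb r^{-2}+\sigma\jb{\sigma r}^{-a}+\sigma^2e^{2x}\jb{\sigma r}^{-2a-1}\Bigr),\\
\sbb[W^a]\lesssim\alpha M\jb r^{-2}.
\end{gathered}
\end{equation}
The latitude of $W^a$ is $O(\alpha)$ there.

Outside $\triangle$, either $x\le-J/2$ or $\sigma r\ge J/4$. Also $\sigma J^{-2a}\le1$. Let $\sa(r)$ and $\sbb(r)$ be the suprema of $\sa[W^a]$ and $\sbb[W^a]$ over the points of the strip outside $\triangle$. Then \eqref{ab}, (A2) and \eqref{w3} imply
\begin{equation}\label{ints}
\int_0^{r_1}\sa\lesssim M^2=2N\sigma,\qquad \int_{R/2}^{r_1}\sa\lesssim\sigma,\qquad \int_0^{r_1}\sbb\lesssim1 .
\end{equation}

\subsection{The exact solution}
Let $\tilde W$ be the angles of $\tilde U$, and let $D=\tilde W-W^a$. Then $D$ vanishes in $\triangle$ and for $x\le-3K$, and $D=\nabla D=0$ on the axis. We claim that
\begin{equation}\label{boot}
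|D|+|\nabla D|\le e^{-N^{1/3}}\qquad\text{for }r\le r_1 .
\end{equation}

Suppose that \eqref{boot} holds for $r\le r_2$. By Lemma \ref{side}, (A3) and \eqref{bd}, the derivatives $\nabla$ and $\partial_t\nabla$ of $\tilde W$ and $W^a$ are at most $e^{CN^{1/10}}$. Since $r_1\le e^{N^{1/10}}$, the bounds \eqref{ints} persist for all the functions $W^a+\theta D$, $0\le\theta\le1$.

Subtract the equations and apply Lemma \ref{energy} with the four terms of \eqref{res}. For the last term use
\[
\mathbf 1_{x\ge-2J}\le e^{2N^{39/40}}e^{N^{1/40}x}.
\]
The four exponents $\lambda_i$ are $\sigma/2$, $Z\sigma$, $\sigma/2$ and $N^{1/40}\sigma$. The third term sees only the second integral in \eqref{ints}. We obtain
\[
\|\nabla D(\cdot,r)\|_{L^2_t}\le N^C\Bigl(e^{-K/2+CN}+e^{-2Z+CN/Z}+e^{-c\sqrt N}+e^{-cN+CN^{39/40}}\Bigr).
\]
The right side is at most $e^{-c\sqrt N}$, with a smaller $c$. Interpolating in $t$ with the bound on $\partial_t\nabla D$ improves \eqref{boot}. By continuity, \eqref{boot} holds up to $r_1$. This proves statement (2).

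It remains to check admissibility in the variables $(\sigma t,\sigma r)$.

For $x\in[-3\tilde R,0]\subset[-J,0]$ the latitude of $\tilde\gamma$ is zero. The $x$-derivative of its longitude is the sum of \eqref{child} and $\sigma^{-1}MH(x/\sigma)$. On the complex domain in (A1), the error term in \eqref{child} is $O(N^{-1/20})e^{\operatorname{Re}x}$, and $\sigma^{-1}H(x/\sigma)=O(\sigma^{-1})$. This gives (A1).

Under the rescaling, $\int\sa\dd r$ is divided by $\sigma$, while $\int\sbb\dd r$ is unchanged. By \eqref{ab}, \eqref{boot} and the old (A2), the new first integral in (A2) is at most
\[
C\sigma^{-1}\bigl(M^2+M^2\sigma R^{-2a}+\sigma\bigr)\lesssim N+\sigma N^{-1/4}\ll\tilde\sigma .
\]
The second quantity in (A2) increases by at most $C\alpha M+e^{-N^{1/4}}\le(2N)^{-1}$. This gives (A2).

Finally, the left side of the new (A3) is at most $M^2/\sigma+CM\le\tilde M^2$. \qed

\section{Proof of Theorems \ref{main} and \ref{wm}}

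\begin{proof}[Proof of Theorem \ref{wm}]
Take $N_0$ large and $N_j=2^jN_0$. Give the index $j$ to the parameters attached to $N_j$, and let $\ell_j=\prod_{i<j}\sigma_i^{-1}$. Since $\log(1/\ell_j)\lesssim\log^2N_j$, we have $R_j\le R_0/\ell_j\le e^{N_j^{1/10}}$.

The curve $\gamma_0=(M_0\int_{-\infty}^tH_*,\,0)$ is $(N_0,R_0)$-admissible. Indeed, by \eqref{mono} the first integral in (A2) is $O(M_0^2R_0^{-2a})\ll\sigma_0$. Proposition \ref{step} now gives $(N_j,R_0/\ell_j)$-admissible curves $\gamma_j$ for all $j$. Let $U_j$ be the wave map with trace $\gamma_j(t/\ell_j)$. Then
\begin{gather*}
U_{j+1}=U_j\quad\text{for }s\le-3K_j\ell_{j+1},\\
|U_{j+1}-U_j|\le e^{-N_j^{1/3}}\quad\text{for }R_j\ell_j\le r\le R_0 .
\end{gather*}
By Proposition \ref{step}(1), Lemma \ref{side} and the equation, the $C^i$ norm of $U_j$ on $\CC\cap\{\rho\le r\le R_0\}$ is at most $C_{i,\rho}\exp(C_i\log^2N_j)$. By interpolation, $U_j$ converges there in $C^\infty$ for each $\rho>0$. On $\{s<0\}$ the sequence is locally eventually constant. So the limit $U$ is a smooth wave map on $\CC\cap\{r\le R_0\}$ minus the vertex, including the boundary $s=0$.

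Consider the point $s=-3K_j\ell_{j+1}$, $r=r_{*,j}\ell_j$, where $r_{*,j}\sim1$ is the radius given by (P) at stage $j$. At this point $U$ agrees with $U_j$ to first order. In the variables of stage $j$, we have $\Phi_-=O(K_j/\sigma_j)$ and $|\Phi_+|\sim1$ there. Hence
\begin{equation}\label{big}
r|\partial_tU|\sim r|\partial_rU|\sim M_j\to\infty ,
\end{equation}
and these points tend to the vertex.

The data $(U,\partial_tU)$ at $t=-1$ are smooth on the closed unit ball. Extend them to smooth radial data on $\R^d$, equal to $((1,0,0),0)$ for $r\ge2$. By finite speed of propagation, the maximal smooth solution agrees with $U$ in $\CC$. We call it $U$ again.

For $t\le t_1<0$, its gradient is bounded in $\CC$. Outside $\CC$ we have $r\ge|t_1|$, and along characteristics
\[
\frac{\mathrm d}{\mathrm dt}|\partial_\pm U|\le\frac a{|t_1|}\bigl(|\partial_+U|+|\partial_-U|\bigr).
\]
So the gradient is bounded everywhere for $t\le t_1$. By the standard continuation criterion, the solution exists on $[-1,0)$. Shifting time by $1$ and using \eqref{big} completes the proof.
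\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=4m$, and let $U$ be given by Theorem \ref{wm} with $d=n+2$. Put $q=U_1+U_2\mathbf i+U_3\mathbf j$ and $X(t,y)=y\,q(t,|y|)$ for $y\in\mathbb H^m$. Since $q$ is smooth and even in $r$, the map $X$ is smooth. It equals $y$ for $|y|\ge3$.

Right multiplication by a unit quaternion is a rotation. So $X$ rotates each sphere $|y|=r$ onto itself, and it is a diffeomorphism with $\det\nabla X=1$. In $\R^n$,
\[
\Box X=y\Bigl(q_{tt}-q_{rr}-\frac{n+1}rq_r\Bigr)=-Q_0(U,U)\,X,
\]
because $n+1=d-1$. Differentiating $|X|^2=|y|^2$ gives $(\nabla X)^TX=y$. Thus \eqref{ela} holds with
\[
p(t,y)=-\int_{|y|}^\infty\rho\,Q_0(U,U)(t,\rho)\dd\rho ,
\]
which is smooth and compactly supported. Moreover
\[
|\partial_tX|=r|\partial_tU|,\qquad |\nabla X|^2=n+r^2|\partial_rU|^2 .
\]
By Theorem \ref{wm}, both quantities are unbounded as $t\to1$.

For $\mathbb T^n$ with $n\ge4$, rescale the four-dimensional solution so that $Y$ and $p$ are supported inside one period cell. Extend it periodically, and take the identity in the remaining $n-4$ variables.
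\end{proof}

\end{document}
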